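\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{regtheo}[theo]{Regularity Theorem}
\newtheorem{fintheo}[theo]{Finiteness Theorem}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\HH{\mathbb H}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\s{\mathfrak s}
\def\Hol{\mathcal H}
\def\Hbar{\overline{\mathcal H}}
\def\TT{\mathcal T}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\title[Zimmer's conjecture for locally free actions]{Transverse metrics and Zimmer's conjecture for locally free actions}
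\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide the measure preserving form of Zimmer's conjecture for smooth locally free actions of higher rank simple Lie groups on closed manifolds, the codimension of the orbits taking the place of the dimension. The isometry assertion is false: $SO_0(r,s)$ has a volume preserving action of codimension $r+s-1$ whose orbit foliation is not Riemannian. It becomes true, with a continuous metric, on an open set of full measure. This follows from a regularity theorem valid for all connected Lie groups with property (T). The finiteness assertion holds in the whole expected range, and so it holds for foliations by higher rank locally symmetric spaces with a transverse invariant measure.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction.}

A smooth action of a connected Lie group $G$ on a closed connected manifold $M$ is \emph{locally free} if its stabilizers are discrete. The orbits are then the leaves of a foliation, of codimension $q$ say, and $G$ acts on the normal bundle $N$ of this foliation. We call a continuous invariant metric on $N$ a \emph{transverse metric}. The first example is the suspension $(G\times F)/\Gamma$ of an action of a cocompact lattice $\Gamma\subset G$ on a closed manifold $F$. Here $q=\dim F$, and transverse metrics correspond to $\Gamma$-invariant metrics on $F$. Other examples come from foliations whose leaves are locally symmetric spaces, studied by Zimmer in \cite{Z82}, \cite{Z88}. In general there is no lattice in sight, and transversals are related only by partially defined holonomy maps.

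\medskip

Let $G$ be simple, with finite centre and real rank at least two. Denote by $n(G)$ the least dimension of a nontrivial real representation of its Lie algebra $\g$. Denote by $d(G)$ the least codimension of a proper subalgebra in a compact form of a simple factor of $\g_\CC$. Zimmer's conjecture (see \cite{Z87}, \cite{BFH}) predicts that a volume preserving action of a lattice on $F$ is isometric if $\dim F<n(G)$, and is finite if also $\dim F<d(G)$. Brown, Fisher and Hurtado \cite{BFH} proved it in many cases. For smooth actions it has now been proved in full by Lee and Miller \cite{LM}. When they are read on the suspension, the two assertions make sense for any locally free action preserving a probability measure:
\begin{itemize}
\item[(I)] if $q<n(G)$, there is a transverse metric;
\item[(F)] if $q<\min\{n(G),d(G)\}$, all orbits are compact.
\end{itemize}
The proofs for lattices use the global action on $F$, and they do not apply to (I) and (F). In the other direction, the structure theorem of \cite{Z88} assumes that a transverse geometric structure is already given. To our knowledge both statements have remained open. We show that (I) is false, that it is true almost everywhere, and that (F) is true.

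\medskip

Our first result is a regularity statement, Theorem \ref{theo:reg}. Let $G$ be any connected Lie group with property (T), and suppose that $N$ has an invariant metric which is merely measurable with respect to some invariant probability measure. Then there is a transverse metric on an open invariant set of full measure. For $q<n(G)$ the hypothesis is supplied by cocycle superrigidity, and we obtain (I) on such a set. The proof occupies Section \ref{sec:metrics}. We run a random walk on the frame bundle of $N$, and show that good behaviour of the walk up to one large finite time forces good behaviour for all time. The condition at a finite time is open, and this is where the open set comes from.

\medskip

In \S\ref{sub:fin} we prove (F), in a sharper form: $M$ is finitely covered by a product $G/\Gamma\times F$, with $G$ acting on the first factor only (Theorem \ref{theo:fin}). For $G=SL_n(\RR)$ the range is $q\le n-1$. It follows that a foliation of small codimension by higher rank locally symmetric spaces, with a transverse invariant measure, has only compact leaves (Corollary \ref{cor:fol}).

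\medskip

In \S\ref{sub:cusp} we disprove (I). For $G=SO_0(r,s)$ we compactify the cusps of a quotient of $G\times\HH^{r+s-1}$, and obtain a volume preserving action with $q=n(G)-1$ and no transverse metric (Theorem \ref{theo:cusp}). Thus the open set of the regularity theorem can be a proper subset of $M$. By \cite{LM} this never happens for a suspension. The relations with that paper are discussed in Remark \ref{rem:final}.

\section{Invariant transverse metrics}\label{sec:metrics}

In this section $G$ is a connected Lie group with property (T), acting smoothly and locally freely on a closed connected manifold $M$. In particular $G$ is unimodular. We fix a smooth vector bundle $E\to M$ of rank $p$, with a smooth lift of the action by linear maps. The letter $C$ stands for constants which may change from line to line.

\subsection{Basic constructions}

\subsubsection{Definitions.}
Let $Y$ be the manifold of triples $y=(x,y^N,y^E)$, where $x\in M$ and where $y^N:\RR^q\to N_x$ and $y^E:\RR^p\to E_x$ are linear isomorphisms. It is a principal bundle over $M$ with group $L=GL_q(\RR)\times GL_p(\RR)$. The right action of $L$ commutes with the action of $G$.

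Choose auxiliary smooth metrics and connections on $TM$, $N$ and $E$. Let $|y|$ be the largest of the norms of $y^N$, $y^E$ and their inverses. The \emph{height} $\hgt(y)=\log|y|\ge0$ is a proper function on $Y$. We give $Y$ an $L$-invariant Riemannian metric, with distance $d$. Since $Y/L$ is compact, the height is Lipschitz.

The space $T_yY$ has a natural filtration whose quotients are the Lie algebra of $L$, the Lie algebra $\g$, and $\RR^q$, the last identification being made by $y^N$. The group $G$ acts trivially on the first and last quotients and by $\Ad$ on the second. Hence fixed densities on the three quotients define a smooth $G$-invariant measure $m$ on $Y$. Each element of $L$ multiplies $m$ by a constant.

Let $\rho$ be a symmetric probability measure on $G$ with a smooth density, positive at $1$ and with compact support $S$. Choose $\lambda\ge1$ such that each $g\in S$ is $e^\lambda$-Lipschitz on $Y$ and changes heights by at most $\lambda$.

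\begin{defi}
The \emph{walk from} $y$ is the process $y_t=g_t\cdots g_1y$, where the $g_t$ are independent with law $\rho$. Its transition operator is
$$Q\varphi(y)=\int\varphi(gy)\,d\rho(g).$$
We write $P$ for the orthogonal projection of $L^2(Y,m)$ onto the $G$-invariant functions.
\end{defi}

Property (T) gives $\kappa\in(0,1)$ such that
\begin{equation}\label{eq:gap}
\|Q^k-P\|\le\kappa^k\qquad(k\ge0).
\end{equation}
The corresponding bound holds, with the same $\kappa$, in every unitary representation of $G$; see \cite[Appendix G.4]{BHV}. We put $\delta_k=\kappa^{k/2}$. As a limit of the $Q^k$, the operator $P$ is positive and does not increase the supremum norm. Both $P$ and $Q$ commute with multiplication by the indicator function of an invariant set.

\subsubsection{Coupling of nearby walks.}
Two nearby points driven by the same increments drift apart exponentially fast along the orbits. They stay together if the increments are slightly changed, for as long as the height is under control.

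\begin{lem}\label{lem:couple}
Let $K\subset Y$ be compact. There is a constant $C_K$ with the following property. Let $y\in K$, $y'\in Y$, $R\ge1$ and $T\ge1$, and suppose that
$$\eta:=C_K\,T R^5\,d(y,y')\le1.$$
Then on the probability space of the walk $(y_t)$ from $y$ there is a process $(y'_t)_{t\le T}$ such that:
\begin{itemize}
\item[(i)] its law is within $\eta$, in total variation, of the law of the walk from $y'$;
\item[(ii)] $d(y_t,y'_t)\le\eta$ whenever $|y_s|\le R$ for all $s<t$.
\end{itemize}
\end{lem}

\begin{proof}
Identify $N_x$ with the orthogonal complement of the orbit, and let $\ex_x:N_x\to M$ be the exponential map. For $y$ over $x$ and small $w\in N_x$, let $y_w$ be the parallel transport of $y$ along $s\mapsto\ex_x(sw)$, $0\le s\le1$. For $\xi\in\RR^q$ and $A\in L$ put
$$y[\xi,A]=y_w\cdot A,\qquad w=y^N\xi .$$

The map $(\gamma,w)\mapsto\gamma\ex_x(w)$ is a local diffeomorphism at $(1,0)$. So for $g$ in a compact neighbourhood of $S$ and for small $w$, there are a unique $\gamma=\gamma(g,x,w)$ near $1$ and a unique small $w'\in N_{gx}$ with
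$$\gamma g\ex_x(w)=\ex_{gx}(w').$$
Moreover $\gamma g\,y_w=(c\cdot gy)_{w'}$, where $c$ is a pair of automorphisms of $N_{gx}$ and $E_{gx}$ which does not depend on the frame $y$. The quantities $\gamma,w',c$ are smooth in $(g,x,w)$. At $w=0$ we have $\gamma=1$ and $c=1$, and $w'=gw+O(|w|^2)$. It follows that
$$\gamma g\cdot y[\xi,A]=(gy)[\xi',A'],\qquad \xi'=(gy^N)^{-1}w',\quad A'=(gy)^{-1}c\,(gy)\,A .$$
If $|y|\le R$, this gives
\begin{equation}\label{eq:onestep}
|\xi'-\xi|\le CR^3|\xi|^2,\qquad \|A'A^{-1}-1\|\le CR^3|\xi| .
\end{equation}
The map $g\mapsto\gamma(g,x,w)g$ is within $C|w|$ of the identity in the $C^1$ sense. It therefore carries $\rho$ to a measure within $C|w|$ of $\rho$ in total variation.

If $C_K$ is large we can write $y'=\gamma_0\cdot y[\xi_0,A_0]$, where $\gamma_0$, $\xi_0$, $A_0$ are within $r=C\,d(y,y')$ of $1$, $0$, $1$. Let $x_t$ be the base point of $y_t$. Define $y'_0=y'$ and $y'_t=g'_ty'_{t-1}$ as follows. As long as $|y_s|\le R$ for all $s<t$, take
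$$g'_t=\gamma(g_t,x_{t-1},y^N_{t-1}\xi_{t-1})\,g_t ,$$
multiplied on the right by $\gamma_0^{-1}$ if $t=1$. Then $y'_t=y_t[\xi_t,A_t]$ for $t\ge1$. Once the condition has failed, take $g'_t=g_t$.

By \eqref{eq:onestep} and induction, $|\xi_t|\le2r$ and $\|A_t-1\|\le CTR^3r$. Hence
$$d(y_t,y'_t)\le C\big(R|\xi_t|+R^2\|A_t-1\|\big)\le CTR^5r .$$
This is (ii). Given $g_1,\dots,g_{t-1}$, the law of $g'_t$ is within $CRr$ of $\rho$. Summing over $t$ gives (i).
\end{proof}

\subsubsection{Typical points.}
Let $\varphi$ be a Lipschitz function on $Y$ with compact support and $|\varphi|\le1$. Fix a Borel representative of $P\varphi$ and put
$$B_k(\varphi)=\{\,|Q^k\varphi-P\varphi|>\delta_k\,\}.$$
Outside this set, $P\varphi$ is close to a function with Lipschitz constant at most $Ce^{\lambda k}$.

\begin{defi}
A point $y$ is \emph{$k$-typical} for $\varphi$ if $P\varphi(gy)=P\varphi(y)$ for almost every $g$, and
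$$Q^t1_{B_j(\varphi)}(y)\le2\kappa^j\qquad\text{for all } j\ge k \text{ and all } t\ge j^2 .$$
\end{defi}

\begin{lem}\label{lem:typical}
We have $P1_{B_k(\varphi)}\le\kappa^k$ almost everywhere. For $k\ge2$, the points which are not $k$-typical form a set of measure at most $C\kappa^{k^2}$.
\end{lem}

\begin{proof}
Write $B_k=B_k(\varphi)$. By \eqref{eq:gap} and Chebyshev's inequality, $m(B_k)\le\|\varphi\|_2^2$. The set $I=\{P1_{B_k}>\kappa^k\}$ is invariant and has finite measure, and
$$\int_IP1_{B_k}\,dm=m(B_k\cap I)\le\delta_k^{-2}\,\|(Q^k-P)(\varphi1_I)\|_2^2\le\kappa^k\,m(I).$$
Hence $m(I)=0$. It follows that $Q^t1_{B_j}\le2\kappa^j$ outside a set of measure at most $\kappa^{2t-2j}m(B_j)$. We sum over $j\ge k$ and $t\ge j^2$. The first condition in the definition holds almost everywhere by Fubini's theorem.
\end{proof}

In particular, almost every point is $k$-typical for large $k$. Also, for any $A>0$ and any compact $K$, every ball of radius $e^{-Ak}$ centred in $K$ contains $k$-typical points once $k$ is large.

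\subsection{Regularity of transverse metrics}

\begin{regtheo}\label{theo:reg}
There are a $G$-invariant open set $U\subset M$ and a continuous $G$-invariant metric on $E|_U$ with the following property. If $\mu$ is an invariant probability measure on $M$, and both $N$ and $E$ have $\mu$-measurable invariant metrics, then $\mu(U)=1$.
\end{regtheo}

\begin{rem}
(a) The case $E=N$ is the one described in the introduction. In \S\ref{sub:fin} we shall also need a bundle of $2$-jets.

(b) No relation is assumed between $\mu$ and Lebesgue measure. The proof shows that finite invariant measures absolutely continuous with respect to Lebesgue measure exist near almost every point of $\mu$.
\end{rem}

The idea is as follows. Suppose that, with definite probability, the walk from $y$ stays at height $O(k)$ up to time $k^2$. By Lemma \ref{lem:couple} it then follows the walk from any point $y'$ exponentially close to $y$. The non-typical points are so rare that $y'$ may be taken typical. After time $k^2$ the walk from $y'$ is governed by the spectral gap, and so it stays low up to time $(k+1)^2$. The coupling passes this information back to $y$. The probabilities lost in the successive steps are summable.

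We now carry this out. Fix a Lipschitz function $f:Y\to[0,1]$ supported in $\{\hgt\le h_0\}$. Then
\begin{equation}\label{eq:support}
Q^kf(y)>0\ \Longrightarrow\ \hgt(y)\le h_0+\lambda k .
\end{equation}
Put $\ell_k=h_0+\lambda k+1$ and $r_k=e^{-Ak}$, where $A>6\lambda+|\log\kappa|$ is fixed. For a compact set $K$ let
$$\eta_k=C_K(k+1)^2e^{5\ell_{k+1}}r_k .$$
By the choice of $A$,
\begin{equation}\label{eq:eta}
e^{\lambda(k+1)}\eta_k=o(\delta_{k+1}).
\end{equation}
For the walk from $y$, and for $v\in\RR$, consider the event
$$\Omega_k(y,v)=\big\{\hgt(y_t)<\ell_k\ \text{ for all } t\le k^2,\ \text{ and }\ |Q^kf(y_{k^2})-v|<3\delta_k\big\}.$$

\begin{lem}\label{lem:step}
Let $K$ be compact and $a>0$. There are an integer $k_0$ and a summable sequence $\epsilon_k$ with the following property. Let $k\ge k_0$, $y\in K$ and $v\ge a$, and suppose that $\Prob\Omega_k(y,v)\ge1/2$. Let $y'$ be $k$-typical for $f$, with $d(y,y')\le r_k$, and put $v'=Pf(y')$. Then
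$$|v'-v|\le5\delta_k,\qquad \Prob\big(\Omega_k(y,v)\setminus\Omega_{k+1}(y,v')\big)\le\epsilon_k .$$
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:couple} with $T=(k+1)^2$ and $R=e^{\ell_{k+1}}$. Let $\mathcal G$ be the event that
\begin{itemize}
\item[--] $Pf(y'_t)=v'$ for all $t\le T$;
\item[--] $y'_t\notin B_k(f)$ for $k^2\le t\le T$;
\item[--] $y'_T\notin B_{k+1}(f)$.
\end{itemize}
Since $y'$ is $k$-typical, $\mathcal G$ fails with probability at most $\epsilon_k=2(2k+3)\kappa^k+\eta_k$. For large $k$ the intersection $\Omega_k(y,v)\cap\mathcal G$ is therefore nonempty. Consider a path in it.

At time $t=k^2$ we have $d(y_t,y'_t)\le\eta_k$. By \eqref{eq:eta}, $|Q^kf(y_t)-Q^kf(y'_t)|\le\delta_k$. As $|Q^kf(y'_t)-v'|\le\delta_k$, we get $|v'-v|\le5\delta_k$.

If $6\delta_k<a$ then $v'>\delta_k$. So $Q^kf(y'_t)>0$ for $k^2\le t\le T$, and \eqref{eq:support} gives $\hgt(y'_t)\le h_0+\lambda k$ for these $t$. Suppose that $\hgt(y_s)<\ell_{k+1}$ for all $s<t$. Then $d(y_t,y'_t)\le\eta_k$, and hence $\hgt(y_t)<\ell_{k+1}$. By induction this bound holds for all $t\le T$.

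Finally, \eqref{eq:eta} and the last condition in $\mathcal G$ give $|Q^{k+1}f(y_T)-v'|\le2\delta_{k+1}$. So the path lies in $\Omega_{k+1}(y,v')$.
\end{proof}

\begin{prop}\label{prop:open}
Let $\nu$ be an ergodic invariant probability measure on $Y$. Then $\nu$-almost every point has a relatively compact open neighbourhood $V$ with the following properties.
\begin{itemize}
\item[(i)] For every $y\in V$, with probability at least $1/2$ the walk from $y$ satisfies $\hgt(y_t)\le C+\lambda\sqrt t$ for all $t$. Here $C$ is independent of $y$.
\item[(ii)] Up to an $m$-null set, $V$ lies in an invariant set $I$ of finite measure such that, for some $h_0$ and all large $k$,
$$P1_{I\cap\{\hgt>h_0+\lambda k\}}\le\kappa^k .$$
\item[(iii)] For each Lipschitz function $\varphi$ with compact support, $P\varphi$ agrees almost everywhere on $V$ with a continuous function.
\end{itemize}
\end{prop}

\begin{proof}
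Choose $f$ as above with $v=\int f\,d\nu>0$, and put $a=v/2$. The spectral gap in $L^2(\nu)$ gives
$$\nu\{|Q^kf-v|>\delta_k\}\le\kappa^k .$$
For large $k$ the height is less than $\ell_k$ outside this set, by \eqref{eq:support}. The walk from a $\nu$-random point is stationary, so
$$\int\big(1-\Prob\Omega_k(y,v)\big)\,d\nu(y)\le(k^2+1)\kappa^k .$$
Therefore $\Prob\Omega_k(y_*,v)\to1$ for $\nu$-almost every $y_*$.

Fix such a point and a compact neighbourhood $K$ of it. Choose $k\ge k_0$ so large that
$$\Prob\Omega_k(y_*,v)>\tfrac34,\qquad\sum_{j\ge k}\epsilon_j<\tfrac14,\qquad\sum_{j\ge k}5\delta_j<a ,$$
and that, for all $j\ge k$, every ball of radius $r_j$ centred in $K$ contains a $j$-typical point for $f$. The event $\Omega_k$ is defined by strict inequalities between continuous functions. By Fatou's lemma, $\Prob\Omega_k(y,v)>3/4$ for all $y$ in an open neighbourhood $V\subset K$ of $y_*$.

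Let $y\in V$. Applying Lemma \ref{lem:step} repeatedly, starting from $v_k=v$, we obtain numbers $v_j\ge a$ with
\begin{equation}\label{eq:survive}
\Prob\bigcap_{j\ge k}\Omega_j(y,v_j)\ge\tfrac12 .
\end{equation}
This proves (i).

Almost every $y\in V$ is itself $j$-typical for some $j\ge k$. We may then take $y'=y$ at the $j$-th step, and we find $Pf(y)\ge a$. So $V$ lies, up to a null set, in $I=\{Pf\ge a\}$. If $\delta_j<a$, then $I\cap\{\hgt>h_0+\lambda j\}\subset B_j(f)$ by \eqref{eq:support}. Now (ii) follows from Lemma \ref{lem:typical}.

For (iii) assume $|\varphi|\le1$; typical now means typical for $\varphi$. Let $j$ be large, and let $z,z'\in V$ be $j$-typical with $d(z,z')\le r_j$. Couple their walks up to time $j^2$, with $R=e^{\ell_j}$. By \eqref{eq:survive}, with probability at least $1/2$ the two endpoints are within $\eta_j$ of each other. With probability at least $1-4\kappa^j-\eta_j$, both endpoints lie outside $B_j(\varphi)$ and $P\varphi$ is constant along each of the two paths. On a path where both events occur, \eqref{eq:eta} gives
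\begin{equation}\label{eq:compare}
|P\varphi(z)-P\varphi(z')|\le3\delta_j .
\end{equation}

Given $y\in V$, choose $j$-typical points $z_j\in V$ with $d(y,z_j)\le r_{j+1}/2$. Then $z_j$ and $z_{j+1}$ are both $(j+1)$-typical and are within $r_{j+1}$ of each other. By \eqref{eq:compare} the sequence $P\varphi(z_j)$ has a limit $u(y)$, and
$$|u(y)-P\varphi(z)|\le C\delta_j$$
for every $j$-typical $z\in V$ within $r_j/2$ of $y$. This holds for all large $j$, locally uniformly in $y$. Two points within $r_j/4$ of each other admit a common $z$, so $u$ is continuous. Taking $z=y$ shows that $u=P\varphi$ almost everywhere on $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:reg}]
For $\zeta\in\RR^p\setminus\{0\}$ put $\psi_\zeta(y)=\log|y^E\zeta|$, so that $|\psi_\zeta|\le\hgt+\big|\log|\zeta|\big|$. Call a point of $Y$ \emph{regular} if it has an open neighbourhood $V$ such that:
\begin{itemize}
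\item[--] up to a null set, $V$ lies in an invariant set $I$ of finite measure on which the height is square integrable;
\item[--] there is a continuous function $\Psi$ on $V\times(\RR^p\setminus\{0\})$ with $\Psi(\cdot,\zeta)=P(\psi_\zeta1_I)$ almost everywhere on $V$, for each $\zeta$.
\end{itemize}
The function $\Psi$ does not depend on the choices, since $P$ commutes with restriction to invariant sets. The actions of $G$ and $L$ commute with $P$, and $\psi_\zeta(yA)=\psi_{A^E\zeta}(y)$, where $A^E$ is the second component of $A$. Hence the regular points form the preimage of an invariant open set $U\subset M$, and
$$\Psi(gyA,\zeta)=\Psi(y,A^E\zeta),\qquad\Psi(y,t\zeta)=\Psi(y,\zeta)+\log|t| .$$
These identities hold almost everywhere, and therefore everywhere by continuity.

Thus $\|y^E\zeta\|=\exp\Psi(y,\zeta)$ defines a continuous, homogeneous, $G$-invariant function on $E|_U$, positive off the zero section. For $\omega\in E_x^*$, take the mean value of $\omega(w)^2$ over the body $\{w\in E_x:\|w\|\le1\}$. This is a continuous invariant metric on $E^*|_U$, and we give $E|_U$ the dual metric.

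The sets $V$ of Proposition \ref{prop:open} consist of regular points. Indeed, let $\chi_k:Y\to[0,1]$ be Lipschitz with compact support and equal to $1$ on $\{\hgt\le h_0+\lambda k\}$. By (ii) the height is square integrable on $I$, and
$$|P(\psi_\zeta1_I)-P(\chi_k\psi_\zeta)|\le Ck\kappa^k$$
almost everywhere on $I$, locally uniformly in $\zeta$. By (iii), $P(\chi_k\psi_\zeta)$ has a continuous version on $V$. This version depends continuously on $\zeta$ in the supremum norm, because $\chi_k\psi_\zeta$ does. The limit as $k\to\infty$ is the required $\Psi$.

Finally let $\mu$ be as in the statement. Haar measure on the orthonormal frames of the measurable metrics lifts $\mu$ to an invariant probability measure on $Y$. By Proposition \ref{prop:open}, almost every point of each of its ergodic components is regular. Hence $\mu(U)=1$.
\end{proof}

\section{Applications}

\subsection{Finiteness in low codimension}\label{sub:fin}

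From now on $G$ is a connected simple Lie group with finite centre and real rank at least two. It has property (T).

\subsubsection{Superrigidity.}
We recall three theorems of Zimmer. They concern an ergodic action of $G$ on a probability space $X$.
\begin{itemize}
\item[(S1)] A Borel cocycle from $G\times X$ to a second countable amenable locally compact group is cohomologous to one with values in a compact subgroup \cite[Theorem 9.1.1]{Z84}.
\item[(S2)] The same holds for a cocycle into $\mathbf H(k)$, where $\mathbf H$ is a linear algebraic group over a local field $k$ of characteristic zero, provided that $k$ is non-archimedean or that there is no nonzero homomorphism of real Lie algebras from $\g$ to the Lie algebra of $\mathbf H(k)$. This is \cite[Theorem 5.2.5]{Z84}, applied to the simple quotients of the algebraic hull, together with (S1).
\item[(S3)] If $X$ is a compact manifold and $G$ acts smoothly on a vector bundle over $X$, the algebraic hull is reductive \cite{Z90}. So every invariant subbundle has a measurable invariant complement.
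\end{itemize}
If $q<n(G)$, then by (S2) the bundle $N$ has a measurable invariant metric for each ergodic invariant measure. Theorem \ref{theo:reg} and ergodic decomposition now give the following.

\begin{cor}\label{cor:ae}
If $q<n(G)$, there is a transverse metric on an invariant open set which has full measure for every invariant probability measure. \qed
\end{cor}

\begin{fintheo}\label{theo:fin}
Let $G$ act smoothly and locally freely on a closed connected manifold $M$, preserving a Borel probability measure. Suppose that $q<\min\{n(G),d(G)\}$. Then there are a cocompact lattice $\Gamma\subset G$, a closed $q$-manifold $F$ with trivial $G$-action, and an equivariant finite covering
$$G/\Gamma\times F\longrightarrow M .$$
\end{fintheo}

\begin{rem}
(a) The bound $n(G)$ cannot be raised. If $\RR^n$ is a nontrivial representation of $G$, the diagonal action on $G/\Gamma\times\mathbb P(\RR^n\oplus\RR)$ has $q=n$, preserves a probability measure, and has noncompact orbits. The suspension of an infinite isometric action of a cocompact lattice shows the same for $d(G)$.

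(b) The invariant measure is needed. For $G=SL_n(\RR)$ the action on $G/\Gamma\times\RR\mathbb P^{n-1}$ is within the range of the theorem and has no compact orbit.
\end{rem}

The main task is to find one compact orbit. We first show that the holonomy germs near a suitable point all extend to a fixed ball. Their closure is then a local Lie group, which superrigidity forces to be trivial.

We fix the setting. Let $\mu$ be an ergodic invariant probability measure. Let $J_x$ be the space of $2$-jets at $x$ of functions which vanish at $x$ and are constant on the plaques of the foliation. There is an exact sequence of $G$-bundles
$$0\to S^2N^*\to J\to N^*\to0 .$$
As $N$ has a measurable invariant metric, the cocycle of $J$ reduces to an amenable group. By (S1), $J$ has a measurable invariant metric as well.

Apply Section \ref{sec:metrics} with $E=N\oplus J$. Let $\nu$ be an ergodic lift of $\mu$ to $Y$, and let $V$ be as in Proposition \ref{prop:open}, around a point $y_*$ of the support of $\nu$. Let $x_*$ and $W$ be the images of $y_*$ and $V$ in $M$. Shrinking $V$, we may assume that $W$ is relatively compact in $U$. We record two consequences of Proposition \ref{prop:open}.
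\begin{itemize}
\item[(W1)] For each $x\in W$, with probability at least $1/2$ the norm of $g_t\cdots g_1$ on $N_x$ is at most $Ce^{\lambda\sqrt t}$ for all $t$.
\item[(W2)] $W$ lies in the support of a finite invariant measure, namely the projection of $m|_I$.
\end{itemize}

\subsubsection{Extension of holonomy.}
The tangent bundle of the foliation is $M\times\g$, and $G$ acts on the second factor by $\Ad$. Fix a smooth projection $\theta:TM\to\g$ onto this subbundle. For $w\in TM$ let $\bar w$ be its image in $N$.

\begin{lem}\label{lem:shear}
There is a constant $C$ such that, whenever $x$ and $gx$ lie in $W$ and $w\in T_xM$, we can write
$$\theta(Dg\,w)=\Ad(g)\big(\theta(w)+X\big)+X',\qquad |X|,|X'|\le C|\bar w| .$$
\end{lem}

\begin{proof}
Put $G_t=g_t\cdots g_1$ and $A_t=\Ad(G_t)$. The adjoint representation is strongly irreducible and has unbounded image. By Furstenberg's theorem \cite[Chapter III]{BL}, the top Lyapunov exponent of $(A_t)$ is positive, and each fixed $X\ne0$ grows at this rate almost surely. Let $\beta>0$ be smaller than this exponent, and define a random seminorm on $\g$ by
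$$|X|_*=\sup\big\{|\omega(X)|:\ \omega\in\g^*,\ |\omega\circ A_s^{-1}|\le e^{-\beta s}\text{ for all }s\ge0\big\}.$$
Then $|A_s^{-1}X|_*\le e^{-\beta s}|X|$ for all $s\ge0$. By Oseledets' theorem, every covector which annihilates the vectors of non-maximal growth has a nonzero multiple which is admissible in the supremum. So $|X|_*>0$ almost surely, for each fixed $X\neq0$. As $|\cdot|_*\le|\cdot|$ and the unit sphere is compact, there is $\epsilon>0$ with
\begin{equation}\label{eq:semi}
\Prob\big(|X|_*\ge\epsilon|X|\big)\ge\tfrac34\qquad\text{for every }X\in\g .
\end{equation}

Let $\mu'$ be any ergodic invariant probability measure on $M$. By (S3) there is a $\mu'$-measurable equivariant projection $w\mapsto\theta(w)+u(x)\bar w$, with $u(x):N_x\to\g$. Equivariance means that
\begin{equation}\label{eq:cob}
u(gx)\,g\bar w-\Ad(g)\,u(x)\bar w=\Ad(g)\theta(w)-\theta(Dg\,w).
\end{equation}
The right side has the form $c(g,x)\bar w$, with $c$ bounded on $S\times M$. Along the walk $x_t=G_tx$ we obtain
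$$u(x)=A_t^{-1}u(x_t)G_t-\sum_{s=1}^tA_s^{-1}c(g_s,x_{s-1})G_{s-1}.$$
By recurrence, for $\mu'$-almost every $x$ we have $\liminf|u(x_t)|<\infty$ almost surely. Take such an $x\in W$ and a unit vector $\bar w\in N_x$, and put $X=u(x)\bar w$. The events in (W1) and \eqref{eq:semi} meet in a set of positive probability. On this set we apply $|\cdot|_*$ to the last identity and let $t\to\infty$ along a subsequence. We get
$$\epsilon|X|\le C\sum_{s\ge1}e^{-\beta s+\lambda\sqrt s}.$$
So $u$ is essentially bounded on $W$, by a constant independent of $\mu'$.

If $x,gx\in W$, then $|g\bar w|\le C|\bar w|$, because of the transverse metric on $U$. Fix $g$. By \eqref{eq:cob}, the assertion holds at $\mu'$-almost every $x\in W\cap g^{-1}W$. By (W2) and ergodic decomposition it holds at a dense set of such $x$. It is a closed condition, so it holds at all of them.
\end{proof}

Let $D\subset W$ be a small coordinate $q$-disc through $x_*$, transverse to the orbits. We identify $TD$ with $N|_D$ and measure lengths in $D$ with the transverse metric. Choose $\epsilon>0$ such that the closed $2\epsilon$-ball about $x_*$ in $D$ is compact. Choose a coordinate ball $\Delta\subset D$ about $x_*$ in which all straight segments have length at most $\epsilon$.

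\begin{lem}\label{lem:extend}
If $x$ and $gx$ lie in $\Delta$, there is a unique smooth map $z\mapsto g(z)$ from $\Delta$ to $G$ such that $g(x)=g$ and $g(z)z\in D$ for all $z$.
\end{lem}

\begin{proof}
By transversality, $\mathcal S=\{(g,z)\in G\times\Delta: gz\in D\}$ is a manifold, and its projection to $\Delta$ is a local diffeomorphism. This gives uniqueness. For existence it is enough to lift each straight segment $z_s$ issuing from $x$.

Let $(g_s,z_s)$ be a lift on a half-open interval. The path $z'_s=g_sz_s$ has the same speed as $z_s$, so it stays in the compact $2\epsilon$-ball. Differentiating and applying $\theta$, we find
$$\dot g_sg_s^{-1}=\theta(\dot z'_s)-\theta(Dg_s\,\dot z_s).$$
By Lemma \ref{lem:shear} this equals $X'_s+\Ad(g_s)X_s$ with $X_s,X'_s$ bounded. Taking the decomposition of least norm makes them continuous in $s$. Hence $g_s=a_sg_0b_s$, where $\dot a_sa_s^{-1}=X'_s$, $b_s^{-1}\dot b_s=X_s$ and $a_0=b_0=1$. So the lift converges in $\mathcal S$ at the end of the interval, and it can be continued.
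\end{proof}

\subsubsection{The closure of the holonomy.}
Let $\Hol$ be the set of maps $h(z)=g(z)z$ from $\Delta$ to $D$ given by Lemma \ref{lem:extend}. It is countable, since $\mathcal S$ is second countable. Its elements are local isometries into a compact subset of $D$. Pullback by the $2$-jet of $h$ is the action of $g(z)^{-1}$ on $J$, which preserves a continuous metric. So $\Hol$ is bounded in $C^2$. Its closure $\Hbar$ in $C^1$ is therefore compact, and consists of local isometries with uniformly Lipschitz derivatives. Lemma \ref{lem:extend} and passage to the limit give the following property.
\begin{itemize}
\item[$(*)$] Suppose that a composite of elements of $\Hbar$ and of their local inverses is defined near a compact connected subset of $\Delta$ and maps it into $\Delta$. Then it agrees near this subset with an element of $\Hbar$.
\end{itemize}

\begin{lem}\label{lem:lie}
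An element of $\Hbar$ is determined by its $1$-jet at any one point of $\Delta$. A neighbourhood of the identity in $\Hbar$ is isomorphic, as a local group, to a neighbourhood of $1$ in a connected Lie group $H$.
\end{lem}

\begin{proof}
We use the following estimate. Suppose that $\|D(h^i)-1\|\le1/2$ on the segment from $w$ to $h(w)$, for all $i<n$. Writing $h^n(w)-w$ as the sum of the terms $h^i(h(w))-h^i(w)$, we get
\begin{equation}\label{eq:nss}
|h^n(w)-w|\ge\tfrac n2\,|h(w)-w| .
\end{equation}

The set of points at which $h_1,h_2\in\Hbar$ have the same $1$-jet is closed. Let $z$ belong to it, and put $h=h_1^{-1}h_2$ near $z$. This map is a local isometry fixing $z$, so it preserves small balls about $z$. By $(*)$ its iterates have uniformly Lipschitz derivatives on such a ball, all equal to $1$ at $z$. By \eqref{eq:nss}, $h$ is the identity near $z$. So the set is also open, which proves the first assertion.

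It follows from this and $(*)$ that composition of germs at $x_*$ makes a neighbourhood of the identity in $\Hbar$ into a locally compact local group. The operations are continuous by compactness and uniqueness. By \eqref{eq:nss} this local group has no small subgroups. Every locally compact local group is locally isomorphic to a topological group \cite{DG}. A locally compact group without small subgroups is a Lie group \cite{MZ}.
\end{proof}

\begin{lem}\label{lem:nohom}
There is no nonzero homomorphism from $\g$ to the complexification $\h_\CC$ of the Lie algebra of $H$.
\end{lem}

\begin{proof}
Otherwise, by the Levi decomposition, there are a simple subalgebra $\s\subset\h$ and a nonzero homomorphism $\g\to\s_\CC$. By Lemma \ref{lem:lie} some point $z$ near $x_*$ is not fixed by the local group of $\s$. Let $\mathfrak l\subsetneq\s$ be the Lie algebra of its stabilizer. The orbit map is injective on a small disc transverse to $\mathfrak l$. By invariance of domain, $\mathfrak l$ has codimension at most $q$ in $\s$.

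Let $X\in\mathfrak l$. The maps $\exp(tX)$ extend to a one-parameter group $k_t$ of germs fixing $z$, and by $(*)$ all the $k_t$ belong to the compact set $\Hbar$. Conjugation by the $k_t$ is therefore equicontinuous at the identity. It sends the local one-parameter group generated by $Z\in\h$ to the one generated by $e^{t\ad X}Z$. So $e^{t\ad X}$ is bounded, and $\ad X$ is semisimple with imaginary eigenvalues. It follows that $\mathfrak l$ lies in the compact part $\mathfrak k$ of a Cartan decomposition $\s=\mathfrak k+\mathfrak p$.

Thus $\mathfrak l$ is a subalgebra of codimension at most $q$ in the compact form $\s_c=\mathfrak k+i\mathfrak p$. It contains no nonzero ideal of $\s_c$, since such an ideal would be an ideal of $\s$. On the other hand, a compact form $\mathfrak u$ of a simple factor of $\g_\CC$ embeds in $\s_c$. Its conjugates span a nonzero ideal, so one of them is not contained in $\mathfrak l$. Then $\mathfrak u$ has a proper subalgebra of codimension at most $q$, contrary to $q<d(G)$.
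\end{proof}

\subsubsection{Compact orbits.}
The next argument applies superrigidity to the holonomy over all local fields. This method is due to Zimmer \cite{Z88}.

\begin{prop}\label{prop:orbit}
The measure $\mu$ is carried by a compact orbit.
\end{prop}

\begin{proof}
Let $\bar Y$ be the frame bundle of $N$, and let $\bar\nu$ and $b_*$ be the images in $\bar Y$ of $\nu$ and $y_*$. Let $\TT$ be a small open neighbourhood of $b_*$ in $\bar Y|_\Delta$. Let $O\subset G$ be a neighbourhood of $1$ such that $O\times\TT\to\bar Y$ is an open embedding. On this set $\bar\nu$ is the product of Haar measure and a finite measure $\nu_\TT$. The latter is invariant under holonomy, because $G$ is unimodular.

The invariant set $G\TT$ has full measure. Choose a Borel map $\sigma:G\TT\to G$ with $\sigma(b)b\in\TT$, and with $\sigma(\gamma z)=\gamma^{-1}$ for $(\gamma,z)\in O\times\TT$. The element $\sigma(gb)\,g\,\sigma(b)^{-1}$ sends the frame $\sigma(b)b\in\TT$ into $\TT$. By Lemma \ref{lem:extend} it determines an element $\alpha(g,b)\in\Hol$. By compactness and Lemma \ref{lem:lie}, all these elements are as close to the identity as we like when $\TT$ is small. So $\alpha$ is a Borel cocycle with values in $H$. Its values generate a countable subgroup $\Lambda_\TT$.

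Choose a smaller neighbourhood $\TT_1$ of $b_*$, and a neighbourhood $\mathcal N$ of the identity in $\Hbar$ whose elements map $\TT_1$ injectively into $\TT$. Put $\Sigma_\TT=\Hol\cap\mathcal N$. This set lies in $\Lambda_\TT$ and is dense in a neighbourhood of $1$ in $H$. We make the following claim.

\smallskip
\emph{Let $\pi$ be a homomorphism from $\Lambda_\TT$ to a second countable locally compact group. If $\pi\circ\alpha$ is cohomologous to a cocycle with values in a closed subgroup $\Pi$, then $\pi(\Sigma_\TT)\subset K^{-1}\Pi K$ for some compact set $K$.}
\smallskip

Indeed, let $\phi(gb)\,\pi(\alpha(g,b))\,\phi(b)^{-1}\in\Pi$ almost everywhere. Call $z\in\TT$ good if $\phi(\gamma z)\in K$ for a set of $\gamma\in O$ of positive measure. Choose $K$ so that the points which are not good have measure less than $\nu_\TT(\TT_1)/2$. Let $h\in\Sigma_\TT$ be given by $z\mapsto g(z)z$. For a set of $z\in\TT_1$ of positive measure, both $z$ and $hz$ are good. For $\gamma,\gamma'\in O$ we have
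$$\alpha\big(\gamma'g(z)\gamma^{-1},\gamma z\big)=h .$$
So there is a set of pairs $(g,b)$ of positive measure on which $\alpha(g,b)=h$ and $\phi(b),\phi(gb)\in K$. The claim follows. We use it three times.

First, exhaust $\Lambda_\TT$ by finitely generated subgroups $\Lambda_n$, and let $G$ act on $L^2(\bar Y\times\Lambda_\TT/\Lambda_n)$ by means of $\alpha$. The indicator function $\xi_n$ of $\bar Y\times\{\Lambda_n\}$ satisfies $\langle Q\xi_n,\xi_n\rangle\to1$. By the spectral gap, one of these representations has a nonzero invariant vector. The points where it has largest modulus form an equivariant family of finite subsets of $\Lambda_\TT/\Lambda_n$. By ergodicity, $\alpha$ is cohomologous to a cocycle into the stabilizer of one finite subset, and this stabilizer lies in a finitely generated group. By the claim, $\Sigma_\TT$ lies in a finitely generated group $\Lambda\subset H$. We now shrink $\TT$ so that the new cocycle takes its values in the old $\Sigma_\TT$. Then $\Lambda_\TT\subset\Lambda$.

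Second, the matrix entries of $\Ad(\Lambda)\subset GL(\h)$ lie in a finitely generated subring $R\subset\RR$. Suppose that $\Ad(\Sigma_\TT)$ is infinite. Any infinite subset of a finitely generated integral domain is unbounded under some embedding of the domain in a local field \cite[Lemma 2.1]{BG}. So there is an embedding $\iota:R\to k$ under which $\Ad(\Sigma_\TT)$ is unbounded. Let $\mathbf H$ be the Zariski closure of $\iota\Ad(\Lambda)$. If $k$ is archimedean we may take $k=\CC$, and $\iota$ extends to an automorphism of $\CC$. A Levi factor of the Lie algebra of $\mathbf H$ is then isomorphic to a Levi factor for the Zariski closure of $\Ad(\Lambda)$. The latter lies in $\ad\h_\CC$, since a linear Lie algebra and its algebraic hull have the same derived algebra. By Lemma \ref{lem:nohom}, (S2) applies to $\iota\Ad\circ\alpha$ in all cases. The claim now says that $\iota\Ad(\Sigma_\TT)$ is bounded, a contradiction. So $\Ad(\Sigma_\TT)$ is finite, and $H$ is abelian.

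Third, $\Lambda_\TT$ is abelian. By (S1) and the claim, $\Sigma_\TT$ is finite. So $H$ is trivial.

For small $\TT$ the cocycle $\alpha$ is therefore trivial. This means that $b\mapsto\sigma(b)b$ is $G$-invariant, and hence almost everywhere constant. So $\mu$ is carried by a single orbit, whose stabilizer is a lattice. As $M$ is compact, there is a neighbourhood of $1$ in $G$ which meets every stabilizer trivially. The lattice is therefore cocompact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:fin}]
Let $x$ lie on a compact orbit. The representation of its stabilizer on $N_x$ has finite image, by Margulis's theorems \cite[Chapter IX]{Mar}. Indeed, the image is relatively compact since $q<n(G)$. If it were infinite, a compact form of a simple factor of $\g_\CC$ would act nontrivially on $S^{q-1}$, which is impossible since $q<d(G)$. Let $\Gamma$ be the kernel of this representation. It is a cocompact lattice. Put
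$$F=\{z\in M:\ \Gamma\text{ fixes }z\text{ and acts trivially on }N_z\}.$$
This set is compact and nonempty. We show that it is a $q$-dimensional submanifold transverse to the orbits.

Let $z\in F$, and let $D_z$ be a transverse disc through $z$. Since $H^1(\Gamma;\RR)=0$, Thurston's stability theorem \cite{Th} shows that the holonomy germs of $\Gamma$ on $D_z$ are trivial. Fix a finite presentation of $\Gamma$. For $w\in D_z$ near $z$, each generator $\gamma$ has a perturbation $\gamma_w$ which fixes $w$ and depends smoothly on $w$. A relator in the $\gamma_w$ is close to $1$ and fixes $w$, so it equals $1$. Thus $\gamma\mapsto\gamma_w$ is a homomorphism. By Weil's local rigidity theorem \cite[Chapters VI, VII]{Rag}, we have $\gamma_w=a(w)\gamma a(w)^{-1}$ with $a$ smooth and $a(z)=1$. The points $a(w)^{-1}w$ form a transverse disc $D'_z$ which is fixed pointwise by $\Gamma$. So $D'_z\subset F$.

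Any point near $z$ can be written $aw$, with $w\in D'_z$ and $a$ near $1$. If it is fixed by $\Gamma$, then for each generator the nearby elements $a^{-1}\gamma a$ and $\gamma$ both fix $w$, and so they coincide. By the Borel density theorem $a=1$. Hence $F$ agrees with $D'_z$ near $z$.

The map $G/\Gamma\times F\to M$, $(g\Gamma,z)\mapsto gz$, is now an equivariant local diffeomorphism from a closed manifold to a connected one. So it is a finite covering.
\end{proof}

\begin{cor}\label{cor:fol}
Let $X$ be an irreducible symmetric space of noncompact type and rank at least two, and let $G$ be the identity component of its isometry group. Let $\mathcal F$ be a smooth foliation of a closed connected manifold, with a smooth leafwise metric for which every leaf is locally isometric to $X$. Suppose that $\mathcal F$ has a nonzero transverse invariant Radon measure and that its codimension is less than $\min\{n(G),d(G)\}$. Then all its leaves are compact and have finite holonomy.
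\end{cor}

\begin{proof}
We use the construction of \cite{Z82}. The Riemannian coverings from $X$ to the leaves form a closed manifold. It is the bundle of leafwise orthonormal frames in which the curvature tensor agrees with that of $X$ at a base point. The group $G$ acts smoothly and locally freely on it by precomposition, and the orbit foliation is the pullback of $\mathcal F$. The transverse measure and Haar measure give a finite invariant measure. Apply Theorem \ref{theo:fin} to a component of positive measure.
\end{proof}

\subsection{Actions with cusps}\label{sub:cusp}

Let $r\ge s\ge2$ and $n=r+s\ge7$, and let $G=SO_0(r,s)$. Then $n(G)=n$ and $d(G)=n-1$.

\begin{theo}\label{theo:cusp}
There is a smooth locally free action of $G$ on a closed connected manifold $M$, with $q=n-1$, which preserves a smooth positive density and has the following properties.
\begin{itemize}
\item[(i)] The complement of a compact invariant hypersurface carries a smooth transverse metric of constant curvature $-1$.
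\item[(ii)] The stabilizer of some point $x$ of this hypersurface acts on $N_x$ with an eigenvalue of modulus different from $1$. In particular $N$ has no invariant metric, continuous or not, defined at all points of $M$.
\end{itemize}
\end{theo}

\begin{proof}
Let $k=\QQ(\sqrt2)$, and consider on $k^n$ the quadratic form
$$\Phi=x_0x_{n-1}+\sum_{i=1}^{r-1}x_i^2-\sqrt2\sum_{j=r}^{n-2}x_j^2 .$$
Its signatures at the two real places of $k$ are $(r,s)$ and $(n-1,1)$, and its Witt index over $k$ is $1$. Subscripts $1$ and $2$ will denote images under these two places. Let $\Lambda$ be a torsion-free subgroup of finite index in $SO(\Phi,\ZZ[\sqrt2])$ which is contained in $G\times SO_0(n-1,1)$. It is a non-uniform lattice. It acts freely and properly on $G\times\HH^{n-1}$ by $\gamma(g,z)=(g\gamma_1^{-1},\gamma_2z)$. Put
$$X=(G\times\HH^{n-1})/\Lambda .$$
Left translation gives a locally free action of $G$ on $X$. It has codimension $n-1$, and it preserves the product volume and the transverse hyperbolic metric. We shall compactify $X$.

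Let $v\in k^n$ be a nonzero isotropic vector, and let $\Lambda_v$ be the stabilizer of the line $kv$. Use the upper half-space model in which $v_2$ is at infinity, and write its points as $(u,1/t)$, with $u\in\RR^{n-2}$ and $t>0$. Put $\sigma=t^{n-2}$. The hyperbolic volume is then a constant multiple of $du\,d\sigma$. Each element of $\Lambda_v$ acts by
\begin{equation}\label{eq:sim}
(u,\sigma)\longmapsto(cAu+b,\ c^{2-n}\sigma),\qquad c>0,\quad A\in O(n-2),\quad b\in\RR^{n-2}.
\end{equation}
It multiplies $v$ by a unit, and units have norm $\pm1$. So it preserves the function
$$\tau_v(g,u,\sigma)=|gv_1|\cdot|\sigma|^{1/(n-2)} .$$

By reduction theory in $\QQ$-rank one \cite{Bo}, there are finitely many such vectors $v$, one for each $\Lambda$-orbit of isotropic lines, and there is $\epsilon>0$, with the following properties. The cusps $\{\sigma>0,\ \tau_v<\epsilon\}/\Lambda_v$ embed disjointly in $X$, their union has compact complement, and each $\{\sigma>0,\ \tau_v=\epsilon\}/\Lambda_v$ is compact.

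The level set $\{\sigma>0,\ \tau_v=\epsilon\}$ projects diffeomorphically and $\Lambda_v$-equivariantly onto $G\times\RR^{n-2}$. So $\Lambda_v$ acts freely, properly and cocompactly on $G\times\RR^{n-2}$. Formula \eqref{eq:sim} makes sense for all real $\sigma$, and therefore
$$Z_v=(G\times\RR^{n-2}\times\RR)/\Lambda_v$$
is a manifold. It has a locally free action of $G$ which preserves the density $dg\,du\,d\sigma$. The invariant hypersurface $\{\sigma=0\}\subset Z_v$ is compact, and $\{\tau_v<\epsilon\}$ is a tubular neighbourhood of it. Removing the hypersurface from this neighbourhood leaves two copies of the cusp, exchanged by $\sigma\mapsto-\sigma$.

Let $M$ be obtained from two copies of $X$ by gluing in these neighbourhoods, one for each $v$. It is a closed connected manifold. The densities agree on the overlaps, and so do the vector fields of $\g$. These fields integrate to an action of the universal cover of $G$ on $M$. The action factors through $G$, because it does so on the dense set $X\sqcup X$. It is locally free, and (i) holds.

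For (ii) we may assume that $v=(1,0,\dots,0)$ is among the chosen vectors. For some unit $\varepsilon$ of infinite order, $\Lambda_v$ contains
$$\gamma=\operatorname{diag}(\varepsilon,1,\dots,1,\varepsilon^{-1}).$$
With a suitable origin for $u$, it acts by $(u,\sigma)\mapsto(cu,c^{2-n}\sigma)$, where $c\ne1$. Then $\gamma_1\in G$ fixes the point of $M$ represented by $(1,0,0)$. It has the eigenvalue $c$ on the normal space at this point.
\end{proof}

\begin{rem}\label{rem:final}
(a) The construction combines two known devices. The cusps are closed by adding a boundary, in the spirit of Borel and Serre \cite{BS}, although here we go to infinity in the factor $\HH^{n-1}$ only. The change of variable from $t$ to $\sigma$, which makes the volume smooth and positive, is that of Katok and Lewis \cite{KL}.

(b) The closest precursor of Theorem \ref{theo:reg} is the theorem of Lee and Miller \cite{LM}. They show that a sufficiently smooth action of a Kazhdan group which preserves a probability measure and a measurable metric on the whole tangent bundle preserves a Riemannian metric. Their hypothesis never holds for a locally free action of a noncompact simple group, which acts along the orbits by $\Ad$. Like them, we start from an invariant measure on frames and first obtain a metric on an open set. They use a quasi-invariant measure on a group of diffeomorphisms for this step, whereas we use only the finite-dimensional space $Y$. They then show that the open set has no boundary. Theorem \ref{theo:cusp} shows that this last step has no analogue for transverse metrics.

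(c) Producing invariant objects by iterated averaging, with control at each scale, is also the method of Fisher and Margulis \cite{FM} for perturbations of isometric actions. Lemma \ref{lem:lie} is a local form of the structure theory of Riemannian foliations \cite{Mo}. That theory assumes a smooth metric and a completeness property, neither of which is given here. Lemmas \ref{lem:shear} and \ref{lem:extend} supply the completeness.

(d) The metric in Theorem \ref{theo:reg} is only shown to be continuous. Theorem \ref{theo:fin} uses higher rank through (S2), (S3) and Margulis's theorems, and we make no finiteness claim for the Kazhdan groups of rank one.
\end{rem}

\end{document}
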